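# Birational superrigidity and K-stability: a proof for factorial Fano varieties and counterexamples in general

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth birationally superrigid Fano variety is K-stable, and hence Kähler–Einstein. K-stability also holds in the locally factorial case. In contrast, we construct K-unstable birationally superrigid Fano varieties with $\mathbb Q$-factorial terminal singularities, including examples of index one. This disproves the conjecture that birationally rigid Fano varieties are K-stable.

## 1. Introduction

We work over $\mathbb C$. A *Fano variety* is a projective klt variety $X$ of dimension $n\ge2$ with $-K_X$ ample. We write $A(E)$ for the log discrepancy of a prime divisor $E$ over $X$.

Let $X$ be a $\mathbb Q$-factorial terminal Fano variety of Picard number one. It is *birationally rigid* if it is the only Mori fibre space in its birational class. It is *birationally superrigid* if, in addition, every birational self-map is an automorphism. By [CS, Theorem 1.26], superrigidity is equivalent to
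$$c\cdot\operatorname{ord}_E\mathcal M\le A(E)-1\tag{1.1}$$
for every exceptional $E$ and every mobile linear system $\mathcal M$ with $c\mathcal M\sim_{\mathbb Q}-K_X$.

The following conjecture goes back to Odaka–Okada [OO] and was formulated by Kim–Okada–Won [KOW1, Conjecture 1.9]. It underlies the computations of alpha invariants in [KOW1, KOW2].

**Conjecture.** *A birationally rigid Fano variety is K-stable.*

The best previous results are as follows.

* Odaka and Okada [OO] proved slope stability, which is weaker than K-stability, for superrigid Fano manifolds of index one with $|-K_X|$ base point free.
* Stibitz and Zhuang [SZ] proved that a superrigid $X$ with $\alpha(X)\ge\frac12$ is K-stable. They asked whether $\alpha(X)>\frac12$ always holds. Cheltsov, Sarikyan and Zhuang [CSZ] found superrigid examples with $\alpha(X)$ arbitrarily close to $\frac12$.
* The conjecture is known for several explicit classes. These include smooth complete intersections of index one whose dimension is at least ten times the codimension [Zh], and quasismooth threefold weighted complete intersections [KOW3, CO, Ok].

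We prove two complementary theorems.

**Theorem A.** *Every locally factorial birationally superrigid Fano variety is K-stable. In particular, by [CDS, Ti], every smooth birationally superrigid Fano variety admits a Kähler–Einstein metric.*

Recall that $X$ is K-unstable (not K-semistable) exactly when $\delta(X)<1$, and that $\alpha(X)\le\delta(X)\le(n+1)\alpha(X)$ [BJ].

**Theorem B.**

1. *For every $n\ge590$ there is a quasismooth weighted hypersurface $X_n$ of dimension $n$ which is a birationally superrigid, K-unstable Fano variety. Moreover $\delta(X_n)\to0$ as $n\to\infty$.*
2. *There are birationally superrigid Fano varieties with $\operatorname{Cl}(X)=\mathbb Z\cdot K_X$ and $\delta(X)$ arbitrarily small.*

Thus the conjecture is false, and the question of Stibitz and Zhuang has a negative answer, even in index one. We have not optimized the dimension. We do not settle the conjecture for manifolds that are rigid but not superrigid.

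Theorem A follows from an inequality that does not involve rigidity. Let $X$ be a locally factorial Fano variety of Picard number one. Write $\operatorname{Cl}(X)=\mathbb ZL$ with $L$ ample and Cartier, and $-K_X\sim\iota L$. For a prime divisor $E$ over $X$ put
$$S(E)=\frac1{L^n}\int_0^\infty\operatorname{vol}(L-tE)\,dt,\qquad 
\eta(E)=\sup\Big\{\frac{\operatorname{ord}_E\mathcal M}{m}:\ \mathcal M\subset|mL|\text{ mobile}\Big\}.$$
Call $E$ *weakly special* if it is an lc place of an lc pair $(X,\Delta)$ with $K_X+\Delta\sim_{\mathbb Q}0$. The variety $X$ is K-stable (resp. K-semistable) if and only if $A(E)-\iota S(E)>0$ (resp. $\ge0$) for all weakly special $E$. This is the valuative criterion [Fu, Li], combined with [LX] and [BLX, Appendix A].

**Theorem C.** *For $X$ as above and every weakly special $E$,*
$$(n+1)\,S(E)\le A(E)+(n+1-\iota)\,\eta(E).$$

Here is the idea. As observed in [SZ], at most one prime divisor $D\subset X$ vanishes along $E$ to normalized order greater than $\eta(E)$. The hypothesis $\alpha(X)\ge\frac12$ in [SZ] bounds the singularities of $D$. We instead restrict sections to $D$, in the spirit of [AZ], and show that worse singularities of $D$ force the restricted sections to vanish less. The tool is a general pseudoeffectivity theorem, proved in §2 with logarithmic Wronskians, the foliation theory of Campana–Păun [CP], and Okounkov bodies. Jets and slopes of the tangent sheaf have been combined before to bound volumes; see for example [BY].

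## 2. A pseudoeffectivity theorem

**Theorem 2.1.** *Let $Z$ be an integral projective variety of dimension $k\ge1$, not necessarily normal, with an ample line bundle $H$. Let $\rho:V\to Z$ be a projective resolution, and put*
$$L=\rho^*H,\qquad W_m=\rho^*H^0(Z,mH),\qquad N_m=\dim W_m .$$
*Let $B$ be a reduced simple normal crossing (snc) divisor on $V$. Let $\Gamma\ge0$ be a $\mathbb Q$-divisor supported on $B$ such that $P=L-\Gamma$ is nef. Suppose that for infinitely many $m$ there is a basis $s_1,\dots,s_{N_m}$ of $W_m$ with*
$$\sum_i\operatorname{div}(s_i)\ge mN_m\Gamma.\tag{2.1}$$
*Then $K_V+B+(k+1)P$ is pseudoeffective.*

### 2.1. Tools

A *movable class* $\gamma$ on $V$ is an element of the dual of the pseudoeffective cone. It defines degrees and slopes of sheaves. We use three known results.

**(F1)** Harder–Narasimhan filtrations with respect to $\gamma$ exist. Reflexive tensor products and symmetric powers of semistable sheaves are semistable ([GKP]; [CP, §2]).

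**(F2)** A foliation $\mathcal F\subset T_V$ with $\mu_{\gamma,\min}(\mathcal F)>0$ is induced by a dominant rational map [CP, Theorem 1.1].

**(F3)** Let $\Delta$ be an snc $\mathbb Q$-divisor with coefficients in $[0,1]$ such that $K_V+\Delta$ is pseudoeffective. If $\mathcal F$ is induced by a dominant rational map, then $K_{\mathcal F}+\Delta^{\rm hor}$ is pseudoeffective. Here $\Delta^{\rm hor}$ is the part of $\Delta$ that dominates the base [CP, Remark 3.3 and Theorem 3.4].

We also need a lemma on convex bodies.

**Lemma 2.2.** *Let $\Omega\subset\mathbb R^k_{\ge0}$ be a compact convex set with nonempty interior, and let $1\le p\le k$. Suppose that its projection $K$ to the first $p$ coordinates has volume at least $1/p!$. Then the mean of $x_1+\dots+x_p$ over $\Omega$ is at least $p/(k+1)$.*

*Proof.* Among subsets of $\mathbb R^p_{\ge0}$ of volume $r^p/p!$, the simplex $\{\sum x_i\le r\}$ minimizes the mean of $\sum x_i$. The minimum is $pr/(p+1)$. This settles the case $p=k$.

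Let $q=k-p>0$. For $x\in K$ let $\varphi(x)$ be the $q$-th root of the volume of the fibre of $\Omega$ over $x$, rescaled so that $\max\varphi=1$. By Brunn–Minkowski, $\varphi$ is concave, and so is
$$r(t)=\big(p!\operatorname{vol}\{\varphi\ge t\}\big)^{1/p},\qquad 0\le t\le1 .$$
Integrating over the sets $\{\varphi\ge t\}$ shows that the mean in question is at least
$$\frac p{p+1}\cdot\frac{\int_0^1r^{p+1}t^{q-1}\,dt}{\int_0^1r^pt^{q-1}\,dt}.$$
Concavity gives $r(t)-tr'(t)\ge r(0)\ge1$ almost everywhere. Multiplying by $r^pt^{q-1}$ and integrating by parts, we get
$$\int_0^1r^pt^{q-1}\,dt\le\Big(1+\frac q{p+1}\Big)\int_0^1r^{p+1}t^{q-1}\,dt .$$
Since $p+1+q=k+1$, the lemma follows. ∎

### 2.2. Proof of Theorem 2.1

The hypotheses persist if $\Gamma$ is replaced by $(1-\varepsilon)\Gamma$. Since the pseudoeffective cone is closed, we may therefore assume that $P$ is nef and big.

Let $c\ge0$ be the least number such that $K_V+B+cP$ is pseudoeffective. We must show that $c\le k+1$, and may assume $c>0$. Then there is a movable class $\gamma\ne0$ with $(K_V+B+cP)\cdot\gamma=0$. All degrees below are taken with respect to $\gamma$. The sheaf $\mathcal T=T_V(-\log B)$ satisfies
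$$\deg\mathcal T=c\,P\cdot\gamma>0.\tag{2.2}$$
Let $0=\mathcal T_0\subset\dots\subset\mathcal T_r=\mathcal T$ be its Harder–Narasimhan filtration. Put $\mathcal Q_j=\mathcal T_j/\mathcal T_{j-1}$ and $p_j=\operatorname{rk}\mathcal T_j$. Let $\mu_1>\dots>\mu_r$ be the slopes of the $\mathcal Q_j$.

**Step 1. The filtration comes from rational fibrations, and $\mu_r\ge0$.**

Suppose $\mu_j>0$. The Lie bracket gives an $\mathcal O$-linear map $\bigwedge^2\mathcal T_j\to\mathcal T/\mathcal T_j$. For $j<r$ it vanishes by (F1), since $2\mu_j>\mu_{j+1}$. So $\mathcal T_j$ is closed under the bracket. Its saturation $\mathcal F_j$ in $T_V$ is a foliation with positive minimal slope. By (F2), it is induced by a rational map.

Let $s$ be the largest index with $\mu_s>0$. Take rational numbers $c'>c$ and $\varepsilon>0$ and an ample divisor $H'$. Apply (F3) to $B+\Delta'$, where $\Delta'\sim_{\mathbb Q}c'P+\varepsilon H'$ is general with small coefficients. In the limit, $K_{\mathcal F_s}+B^{\rm hor}+cP$ is pseudoeffective.

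The foliation $\mathcal F_s$ is not tangent to any component of $B^{\rm hor}$. So $\mathcal T_s\ne\mathcal F_s$ at the generic point of each such component. Hence
$$\deg\mathcal T_s\le-(K_{\mathcal F_s}+B^{\rm hor})\cdot\gamma\le c\,P\cdot\gamma=\deg\mathcal T .$$
It follows that either $s=r$, or $s=r-1$ and $\mu_r=0$.

Thus all slopes are nonnegative, and every $\mathcal T_j$ is closed under the bracket. The fields of rational first integrals of the $\mathcal T_j$ are nested and have transcendence degrees $k-p_j$. We can therefore choose rational functions $z_1,\dots,z_k$ which, on a dense open set, are étale coordinates such that
$$\mathcal T_j=\langle\partial/\partial z_1,\dots,\partial/\partial z_{p_j}\rangle\quad\text{for all }j.$$

**Step 2. An adapted Okounkov body.**

Well-order $\mathbb N^r$ by comparing the last entry at which two vectors differ. The unit vectors then satisfy $e_1<\dots<e_r$. For $a\in\mathbb N^k$ define $\kappa(a)\in\mathbb N^r$ by
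$$\kappa(a)_j=\sum_{p_{j-1}<i\le p_j}a_i .$$
Order $\mathbb N^k$ first by $\kappa(a)$, and break ties lexicographically. This is a well-order compatible with addition.

Fix a very general point $x\in V$. For $0\ne s\in W_m$, let $\nu(s)$ be the least exponent in the Taylor expansion of $s$ in the variables $z_i-z_i(x)$. The set $\Sigma_m=\nu(W_m\setminus0)$ has $N_m=O(m^k)$ elements.

The semigroup $\bigcup_m\{m\}\times\Sigma_m$ generates $\mathbb Z^{k+1}$. Indeed, $0\in\Sigma_m$ for $m\gg0$, and each $z_i-z_i(x)$ is a ratio of elements of some $W_m$. By [KK, §1] or [Bo], the closure $\Omega$ of $\bigcup_m\frac1m\Sigma_m$ is a compact convex set with nonempty interior, and the sets $\frac1m\Sigma_m$ equidistribute in $\Omega$.

Let $Z_j\subset Z$ be the closure of the image of the leaf of $\mathcal T_j$ through $x$. It has dimension $p_j$. If $s$ does not vanish identically on this leaf, then $\nu(s)\in\mathbb N^{p_j}\times0$, and $\nu(s)$ is the least exponent of the restriction of $s$. So for $m\gg0$,
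$$\#\big(\Sigma_m\cap(\mathbb N^{p_j}\times0)\big)\ge h^0(Z_j,mH)=(H^{p_j}\cdot Z_j)\frac{m^{p_j}}{p_j!}+o(m^{p_j}).$$
Since $H$ is an ample *line bundle*, $H^{p_j}\cdot Z_j\ge1$. Hence $\Omega\cap(\mathbb R^{p_j}\times0)$ has volume at least $1/p_j!$, and Lemma 2.2 applies with $p=p_j$.

Put $\mu_{r+1}=0$ and $\mu\cdot\kappa=\sum_j\mu_j\kappa_j$. Then
$$\mu\cdot\kappa(a)=\sum_j(\mu_j-\mu_{j+1})(a_1+\dots+a_{p_j}),$$
and all coefficients $\mu_j-\mu_{j+1}$ are nonnegative by Step 1. Therefore
$$\lim_{m\to\infty}\frac1{mN_m}\sum_{a\in\Sigma_m}\mu\cdot\kappa(a)\ \ge\ \sum_j(\mu_j-\mu_{j+1})\frac{p_j}{k+1}=\frac{\deg\mathcal T}{k+1}.\tag{2.3}$$

**Step 3. The Wronskian estimate.**

Fix $m$ satisfying (2.1). We work on the open set $U\subset V$ where all $\mathcal Q_j$ are locally free. Its complement has codimension at least two, so coherent sheaves on $U$ have well-defined degrees.

For $\kappa\in\mathbb N^r$, let $\mathcal D_\kappa$ be the left $\mathcal O_U$-module of differential operators $\mathcal O(mL)\to\mathcal O$ locally generated by the compositions
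$$\xi_1\circ\dots\circ\xi_l\circ\phi,\qquad \phi\in\mathcal O(-mL),\quad\xi_i\in\mathcal T_{j_i},\quad e_{j_1}+\dots+e_{j_l}\le\kappa .$$
Put $\mathcal D_{<\kappa}=\bigcup_{\kappa'<\kappa}\mathcal D_{\kappa'}$, with $\mathcal D_{<0}=0$.

We have $[\mathcal T_i,\mathcal T_j]\subset\mathcal T_{\max(i,j)}$. So, modulo $\mathcal D_{<\kappa}$, such a composition is independent of the order of the $\xi_i$ and is $\mathcal O$-multilinear. It vanishes if some $\xi_i$ lies in $\mathcal T_{j_i-1}$. This gives a surjection
$$\bigotimes_j\operatorname{Sym}^{\kappa_j}\mathcal Q_j\otimes\mathcal O(-mL)\twoheadrightarrow\mathcal D_\kappa/\mathcal D_{<\kappa}.\tag{2.4}$$
By (F1), the source is semistable of slope $\mu\cdot\kappa-mL\cdot\gamma$.

Applying operators to elements of $W_m$ defines $\mathcal O$-linear maps $\mathcal D_\kappa\to W_m^*\otimes\mathcal O_U$. Let $\mathcal E_\kappa$ and $\mathcal E_{<\kappa}$ be the images of $\mathcal D_\kappa$ and $\mathcal D_{<\kappa}$, and let $\mathcal E=\bigcup_\kappa\mathcal E_\kappa$. Since $U$ is noetherian and $\mathbb N^r$ is well-ordered, these sheaves form a finite filtration of $\mathcal E$ with graded pieces $\mathcal E_\kappa/\mathcal E_{<\kappa}$.

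As $x$ is very general, $\operatorname{rk}\mathcal E_\kappa$ is the dimension of the span in $W_m^*$ of the Taylor coefficients at $x$ whose exponents satisfy $\kappa(a)\le\kappa$. The analogous statement holds for $\mathcal E_{<\kappa}$. Hence
$$\operatorname{rk}(\mathcal E_\kappa/\mathcal E_{<\kappa})=\#\{a\in\Sigma_m:\kappa(a)=\kappa\},\qquad\operatorname{rk}\mathcal E=N_m .$$
Each graded piece is a quotient of the semistable sheaf in (2.4), and torsion sheaves have nonnegative degree. Thus
$$\deg\mathcal E\ge\sum_{a\in\Sigma_m}\mu\cdot\kappa(a)-mN_m\,L\cdot\gamma .$$

On the other hand, let $G_i$ be the part of $\operatorname{div}(s_i)$ supported on $B$. Logarithmic vector fields preserve the ideal $\mathcal O(-G_i)$. In the basis dual to $(s_i)$, we therefore have an inclusion $\mathcal E\subset\bigoplus_i\mathcal O(-G_i)$ of sheaves of equal rank. By (2.1),
$$\deg\mathcal E\le-mN_m\,\Gamma\cdot\gamma .$$
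The two bounds give
$$P\cdot\gamma\ge\frac1{mN_m}\sum_{a\in\Sigma_m}\mu\cdot\kappa(a).$$
Let $m\to\infty$. By (2.3) and (2.2), $(k+1)P\cdot\gamma\ge c\,P\cdot\gamma$. Hence $c\le k+1$. ∎

## 3. Proofs of Theorems C and A

Write $A,S,\eta$ for $A(E),S(E),\eta(E)$. Let $\tau=\sup\{t:\operatorname{vol}(L-tE)>0\}$, so that $S\le\tau$ and $\eta\le\tau$.

If $E\sim\lambda L$ is a divisor on $X$, then $A=1$, $\eta=0$ and $(n+1)S=1/\lambda\le1$. So Theorem C holds in this case. Assume from now on that $E$ is exceptional.

### 3.1. Birational models

Since $E$ is weakly special, [BCHM, Corollaries 1.4.3 and 1.3.2] give a birational morphism $Y\to X$ extracting only $E$, where $Y$ is a $\mathbb Q$-factorial Mori dream space of Picard number two. On $Y$ and its small modifications, we write $L$ and $E$ for the transforms of the pullback of $L$ and of $E$. Then
$$K_Y+E\equiv-\iota L+AE .$$

The effective cone of $Y$ is spanned by $E$ and $L-\tau E$. The movable cone is spanned by $L$ and $L-\eta E$. By [HK], the latter is the union of the nef cones of finitely many small $\mathbb Q$-factorial modifications of $Y$. These cones are rational and spanned by semiample divisors. Let $Y'$ be the modification on which $L-tE$ is ample for $t$ slightly less than $\eta$.

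Let $\widehat Y$ be a smooth projective variety dominating all these models, such that $g:\widehat Y\to Y'$ is a log resolution of all divisors considered below. Let $\widehat L$ be the pullback of $L$ from $X$.

For rational $t\in[0,\eta]$, let $P_t$ be the pullback to $\widehat Y$ of $L-tE$ from a model on which it is nef. Put $\Gamma_t=\widehat L-P_t$. This divisor is exceptional over $X$. For $0\ne s\in H^0(X,mL)$,
$$\operatorname{ord}_Es\ge mt\quad\Longrightarrow\quad\operatorname{div}_{\widehat Y}(s)\ge m\Gamma_t,\tag{3.1}$$
because the difference is the pullback of an effective divisor.

For sufficiently divisible $m$, semiampleness shows that $m\Gamma_t$ is exactly the fixed part of the sections in (3.1). Hence $0\le\Gamma_t\le\Gamma_\eta$. The negativity lemma, applied to the nef divisors $P_t$ and $\widehat L$, gives
$$P_t\le g^*(L-tE),\qquad 0\le\Gamma_t\le\Gamma_\eta\le\eta\,g^*E.\tag{3.2}$$
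The difference in the first inequality is $g$-exceptional.

### 3.2. The case $\eta=\tau$

Put $R_m=H^0(X,mL)$ and $h(m)=\dim R_m$. Let $w(m)$ be the sum of the orders along $E$ of a basis of $R_m$ compatible with the filtration by $\operatorname{ord}_E$. Then $w(m)/(m\,h(m))\to S$ [BJ].

Fix a rational $t\in(0,S)$. For $m\gg0$, applying (3.1) to the product of the elements of such a basis gives (2.1) with $\Gamma=\Gamma_t$. By (3.2), Theorem 2.1 applies with $Z=X$, $V=\widehat Y$ and $B=\operatorname{Supp}g^*E$. Pushing forward to $Y'$, we find that
$$K_{Y'}+E+(n+1)(L-tE)\equiv(n+1-\iota)L-\big((n+1)t-A\big)E$$
is pseudoeffective. Thus $(n+1)t-A\le(n+1-\iota)\tau$. Letting $t\to S$ proves Theorem C in this case.

### 3.3. The case $\eta<\tau$

Now $L-\eta E$ is big and semiample on $Y'$, and lies on the boundary of the movable cone. So it defines a birational morphism $\psi$ that contracts a prime divisor $D'$.

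A general contracted curve $C\subset D'$ satisfies
$$(L-\eta E)\cdot C=0,\qquad E\cdot C>0,\qquad D'\cdot C<0 .$$
In particular $D'\ne E$. Let $D\sim\lambda L$ be the corresponding prime divisor on $X$. Since $L$ generates $\operatorname{Cl}(X)$, we have $\lambda\ge1$.

Every prime divisor other than $D'$ has nonnegative degree on $C$. So a section of $mL$ that does not vanish on $D$ has order at most $m\eta$ along $E$. Since $\tau>\eta$, it follows that $\operatorname{ord}_ED=\lambda\tau$. That is, $D'\equiv\lambda(L-\tau E)$.

**Step 1. Restriction to $D$.**

Let $u\in R_\lambda$ define $D$. For $m\gg0$, choose a basis of $R_m$ compatible both with $\operatorname{ord}_E$ and with the subspace $uR_{m-\lambda}$. The basis elements outside this subspace restrict to a basis of $H^0(D,mL)$. Let $N_m$ be their number and $w_D(m)$ the sum of their orders along $E$. Then $w_D(m)\le\eta mN_m$, and
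$$w(m)-w(m-\lambda)=\lambda\tau\,h(m-\lambda)+w_D(m).$$
We have the asymptotics
$$h(m)\sim\frac{L^n}{n!}m^n,\qquad mN_m\sim n\lambda\frac{L^n}{n!}m^n,\qquad w(m)\sim S\frac{L^n}{n!}m^{n+1}.$$
So if $w_D(m)\le tmN_m$ for all large $m$, summing the recursion gives $(n+1)S\le\tau+nt$.

Define $\sigma$ by $(n+1)S=\tau+n\sigma$. Fix a rational $t\ge0$ such that $t<\sigma$ or $t=0$. By the above, $w_D(m)\ge tmN_m$ for infinitely many $m$. In particular $t\le\eta$.

Let $V\subset\widehat Y$ be the strict transform of $D$, and let $B=\operatorname{Supp}(g^*E|_V)$. Apply (3.1) to the product of the $N_m$ sections above, and restrict to $V$. This gives (2.1) with $Z=D$, $H=L|_D$ and $\Gamma=\Gamma_t|_V$. By (3.2), $\Gamma$ is supported on $B$. Since $\dim D=n-1$, Theorem 2.1 shows that
$$K_V+B+nP_t|_V\quad\text{is pseudoeffective.}\tag{3.3}$$

**Step 2. Adjunction.**

Write $g^*(K_{Y'}+D'+E)=K_{\widehat Y}+V+\Theta$. The pushforward of $\Theta|_V$ to the normalization $D^\nu$ of $D'$ is the different, which is effective [Ko, §4.1].

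We claim that every component $F$ of $B$ that is not exceptional over $D'$ has coefficient at least $1$ in $\Theta|_V$. Let $v\in F$ be general and put $y=g(v)$. Then $y\in E$, and $g^{-1}(y)\cap V$ is finite. Let $\Theta^{\ge1}$ be the union of the components of $\Theta$ with coefficient at least $1$. By the connectedness theorem [KM, Theorem 5.48], the set
$$g^{-1}(y)\cap(V\cup\Theta^{\ge1})$$
is connected. It meets $\Theta^{\ge1}$, because $\Theta^{\ge1}$ contains the strict transform of $E$. If $v\notin\Theta^{\ge1}$, then $v$ is an isolated point of this set but not its only point, a contradiction. So $v\in\Theta^{\ge1}$. The claim follows because $V+\Theta$ has snc support.

Thus $\Theta|_V-B$ is effective away from the divisors that are exceptional over $D^\nu$.

**Step 3. Intersection with contracted curves.**

Let $C$ be a general complete intersection curve in a component of a general fibre of $D^\nu\to\psi(D')$. It avoids the subset of codimension at least two over which $V\to D^\nu$ is not an isomorphism. So we may regard $C$ as a curve on $V$. These curves cover a dense subset of $V$.

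Put $e=g^*E\cdot C>0$, so that $g^*L\cdot C=\eta e$. By (3.3), Step 2 and (3.2),
$$\begin{aligned}0&\le(K_V+B+nP_t|_V)\cdot C\\&\le g^*\big(K_{Y'}+E+D'+n(L-tE)\big)\cdot C\\&=e\,\big(A-\iota\eta-\lambda(\tau-\eta)+n(\eta-t)\big).\end{aligned}$$
Letting $t\to\max(\sigma,0)$, we obtain
$$(n+1)S=\tau+n\sigma\le A+(n+1-\iota)\eta-(\lambda-1)(\tau-\eta).$$
Since $\lambda\ge1$, this proves Theorem C. ∎

### 3.4. Proof of Theorem A

Theorem C can be rewritten as
$$A(E)-\iota S(E)\ \ge\ \frac{n+1-\iota}{n+1}\,\big(A(E)-\iota\eta(E)\big).\tag{3.4}$$
The Kobayashi–Ochiai theorem, which holds for klt Fano varieties with $L$ Cartier, gives $\iota\le n+1$, with equality only for $\mathbb P^n$.

Let $X$ be superrigid. Then $X\not\cong\mathbb P^n$, so $\iota\le n$. We have $\iota\eta(E)\le A(E)-1$: this is (1.1) for exceptional $E$, and is trivial for divisors on $X$. So the right side of (3.4) is positive for every weakly special $E$. Hence $X$ is K-stable. ∎

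Inequality (3.4) also gives the following.

**Corollary 3.1.** *Let $X$ be a locally factorial Fano variety of Picard number one. If $(X,M)$ is log canonical for every mobile boundary $M\sim_{\mathbb Q}-K_X$, then $X$ is K-semistable.*

## 4. Counterexamples

This section is independent of §§2–3.

### 4.1. A criterion for superrigidity

Let $Q=q_1\cdots q_l$ with pairwise coprime $q_j\ge2$. A *block of level $Q$* is a list of integers consisting of $N_j\ge2q_j+1$ copies of $Q/q_j$ for each $j$, together with any number of copies of $Q$.

Consider a weighted hypersurface $X=\{F=0\}$ of degree $d$ and dimension $n$. The variables $u,x_i,y_j$ have weights $1,a_i,b_j$. Put
$$f=\sum_ix_i^{d/a_i},\qquad g=\sum_jy_j^{(d-1)/b_j}.$$
We allow two types.

* **Type I.** $F=u^d+f(x)$, where $(a_i)$ is a block whose level divides $d$. There are no variables $y_j$.
* **Type II.** $F=u^d+u\,g(y)+f(x)$, where $(a_i)$ is as before and $(b_j)$ is a block whose level divides $d-1$.

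We assume that all exponents in $f$ and $g$ are at least $3$. Let $\iota$ be the sum of the weights minus $d$. Let $a$ be the least weight of a variable other than $u$. Put $h=1$ in type I and $h=\min_i(d/a_i)$ in type II.

**Proposition 4.1.** *If $\iota>0$ and $4hd\iota^2\le a^2$, then $X$ is a birationally superrigid Fano variety with $\operatorname{Cl}(X)=\mathbb Z\cdot\mathcal O(1)$ and $-K_X=\mathcal O(\iota)$.*

*Proof.* **Step 1. The class group.**

Let $\widehat X\subset\mathbb A^{n+2}$ be the affine cone. Its singular locus is the origin in type I, and $\{u=x=g(y)=0\}$ in type II. In both cases it has codimension at least $4$ in $\widehat X$. By Grothendieck's theorem [SGA2, XI.3.14], the graded coordinate ring is a unique factorization domain.

Blocks have the following property, where braces denote fractional parts.

> $(*)$ Let $0\ne\theta\in\mathbb Q/\mathbb Z$ annihilate the weight of some variable. Then for some $q\ge2$, there are at least $2q+1$ variables $t\ne u$ with $\{\theta\deg t\}\ge1/q$.

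Indeed, the given variable is not $u$, so $\theta$ annihilates the level $Q$ of its block. The numbers $Q/q_j$ have no common factor. So $\theta Q/q_j$ is a nonzero $q_j$-torsion element for some $j$.

By $(*)$, at least five coordinates vanish at any point with nontrivial stabilizer. Thus $\mathbb C^*$ acts freely on $\widehat X$ in codimension one. Hence $\operatorname{Cl}(X)=\mathbb Z\cdot\mathcal O(1)$, the variety $X$ is $\mathbb Q$-factorial, and $-K_X=\mathcal O(\iota)$ by adjunction.

**Step 2. Every exceptional divisor $E$ has $A(E)\ge2$.**

Choose a variable $w$ that does not vanish identically on the centre of $E$, and let $U=\widehat X\cap\{w=1\}$. The cyclic quotient map $U\to X\cap\{w\ne0\}$ is étale in codimension one. Extend $\operatorname{ord}_E$ to a $\mathbb Q$-valued valuation $v$ of $\mathbb C(U)$. Then $A(E)=A_U(v)$.

Let $\theta=v(u)\bmod\mathbb Z$. For each variable $t$, the function $t/u^{\deg t}$ lies in $\mathbb C(X)$. So $v(t)\equiv\theta\deg t\pmod{\mathbb Z}$. In particular $\theta\deg w=0$.

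Let $z$ be a general point of the centre of $v$. We choose a variable $w'\ne w$ as follows.

* If $\widehat X$ is smooth at $z$, Euler's relation lets us choose $w'$ with $\partial F/\partial w'(z)\ne0$.
* Otherwise $w$ is a $y$-variable and $g(z)=0$. Then another $y$-variable $w'$ is nonzero at $z$, and $\partial F/\partial w'$ is $u$ times a unit near $z$.

The canonical sheaf of $U$ is generated by $\big(\bigwedge_{t\ne w,w'}dt\big)/(\partial F/\partial w')$. A wedge product of forms $dt/t$ has at most a simple pole along any divisor over $U$. So in both cases
$$A_U(v)\ge\sum_{t\ne u,w,w'}v(t).\tag{4.1}$$

If $\theta\ne0$, then by $(*)$ at least $2q$ terms in (4.1) are at least $1/q$. So $A(E)\ge2$.

If $\theta=0$, the Kummer extension $\mathbb C(U)=\mathbb C(X)(u)$ is unramified at $E$. Then $v$ is the order along an exceptional divisor over $U$. If $z$ is a smooth point, this gives $A_U(v)\ge2$. If $z$ is singular, then $v(x_i)\ge1$ for all $i$, and (4.1) gives the same bound.

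In particular, $X$ is terminal.

**Step 3. Mobile linear systems.**

Let $\mathcal M\subset|\mathcal O_X(m)|$ be mobile, and let $G_1,G_2$ be equations of two general members. Then $Z=\{F=G_1=G_2=0\}\subset\mathbb A^{n+2}$ is a complete intersection of codimension three. We claim that
$$\operatorname{mult}_zZ\le dm^2/a^2\quad\text{for all }z\in Z.\tag{4.2}$$

This is the multiplicity bound of Johnson and Kollár [JK], and we recall a proof. By semicontinuity along $\mathbb C^*$-orbits, it suffices to take $z=0$. Degenerate $Z$ to a monomial scheme. Its cycle is $\sum c_\Lambda\Lambda$, a sum of coordinate subspaces of codimension three. By semicontinuity, $\operatorname{mult}_0Z\le\sum c_\Lambda$. The weighted degree is preserved, so
$$dm^2=\sum_\Lambda c_\Lambda\prod_{t|_\Lambda=0}\deg t\ \ge\ a^2\sum_\Lambda c_\Lambda .$$
This proves (4.2).

Fix $z\in Z\setminus\{0\}$. Cut $\widehat X$ by $n-1$ general affine hyperplanes through $z$, obtaining a surface germ $\Sigma$. If $\widehat X$ is smooth at $z$, so is $\Sigma$.

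Otherwise $F=uG+f$, where $G=u^{d-1}+g$ and $du,dG$ are independent at $z$. The function $f$ has multiplicity $h\ge3$ at $z$. It has order exactly $h$ on the smooth curve $u=G=0$ in the general three-dimensional linear section. So $\Sigma$ is an $A_{h-1}$ singularity.

In either case $\Sigma$ has a cover by $(\mathbb C^2,0)$ of degree at most $h$, étale in codimension one. By (4.2), the pullbacks of $G_1$ and $G_2$ have intersection number at most $hdm^2/a^2$. So one of them, say that of $G_1$, has multiplicity at most
$$m\sqrt{hd}/a\le m/(2\iota).$$
Hence $(\Sigma,\frac{2\iota}m\operatorname{div}G_1)$ is lc. By inversion of adjunction, $(\widehat X,\frac{2\iota}m\operatorname{div}G_1)$ is lc at $z$.

It follows that $(X,\frac{2\iota}m\mathcal M)$ is lc. By Step 2, every exceptional $E$ satisfies
$$\tfrac\iota m\operatorname{ord}_E\mathcal M\le\tfrac12A(E)\le A(E)-1 .$$
This is (1.1). ∎

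### 4.2. Proof of Theorem B(1)

Let $q_j$ be the $j$-th prime, and put
$$s_l=q_1+\dots+q_l,\qquad Q_l=q_1\cdots q_l,\qquad\varepsilon_l=108\,s_{l+1}^3\,q_l^2/Q_l .$$
We have $s_{12}=197$, $s_{13}=238$ and
$$\varepsilon_{12}=\frac{108\cdot238^3\cdot37^2}{7420738134810}<1 .$$
Bertrand's postulate gives $q_{l+1}\le2q_l$ and, by induction, $s_{l+2}\le2s_{l+1}$. So $\varepsilon_{l+1}/\varepsilon_l\le16/q_l<\frac12$ for $l\ge12$.

Given $n\ge590$, choose $l\ge12$ with $3s_l\le n+1<3s_{l+1}$. Put
$$Q=Q_l,\qquad c=\lfloor\varepsilon_l^{-1/2}\rfloor\ge1,\qquad\iota=c(n+2).$$
Then $\iota<Q$. For $j\le l$, choose $N_j\in[2q_j+1,3q_j]$ with
$$N_jQ/q_j\equiv\iota-1\pmod{q_j}.$$
Add copies of $Q$ to obtain a block $a_1,\dots,a_{n+1}$.

The integer $d=1+\sum a_i-\iota$ is divisible by $Q$, and $3Q\le d\le(n+1)Q$. Let
$$X_n=\Big\{u^d+\sum_ix_i^{d/a_i}=0\Big\}\subset\mathbb P(1,a_1,\dots,a_{n+1}).$$
This hypersurface is quasismooth and of type I, with $a=Q/q_l$. We have
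$$4d\iota^2\le4c^2(n+2)^3Q\le c^2\varepsilon_l\,Q^2/q_l^2\le a^2 .$$
By Proposition 4.1, $X_n$ is birationally superrigid.

The prime divisor $D=\{u=0\}$ satisfies $\iota D\sim-K_{X_n}$. So $\alpha(X_n)\le1/\iota$, and
$$\delta(X_n)\le\frac{n+1}{\iota}<\frac1c\le1 .$$
This is an instance of the Lichnerowicz obstruction of [GMSY]. Finally, $c\to\infty$ as $n\to\infty$. ∎

### 4.3. Proof of Theorem B(2)

Fix $\varepsilon=1/30$. We first show that there are arbitrarily large $d$ such that every prime power dividing $d(d-1)$ is at most $d^\varepsilon$. The construction is classical; compare [BW].

Choose $e$ with $\varphi(e)<\varepsilon e$, where $\varphi$ is Euler's function. Let $t$ be the product of the first $k$ primes, and put $d=t^e$. For $k\gg0$, the prime powers dividing $d$ are at most $d^\varepsilon$. A prime $\ell$ dividing $d-1$ is odd. Let $o$ be the order of $t$ modulo $\ell$, and let $\Phi_o$ be the cyclotomic polynomial. Then
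$$v_\ell(t^e-1)=v_\ell(\Phi_o(t))+v_\ell(e/o).$$
So the $\ell$-part of $d-1$ is at most $e(t+1)^{\varphi(e)}$, which is at most $d^\varepsilon$ for $k\gg0$.

Take such a $d$, sufficiently large. By collecting prime power factors, write
$$d=cQ,\qquad d-1=c'Q',\qquad d^{5\varepsilon}\le c\le d^{6\varepsilon},\qquad d^\varepsilon\le c'\le d^{2\varepsilon}.$$
Factor $Q=\prod q_j$ and $Q'=\prod q'_j$ into powers of distinct primes. Each product has at most $\log_2d$ factors, and each factor is at most $d^\varepsilon$.

Let $(a_i)$ be the block of level $Q$ with $N_j=3q_j$ and no copies of $Q$. Its sum $T$ satisfies
$$T\le3d^{1-5\varepsilon}\log_2d .$$
Choose $N'_j\in[2q'_j+1,3q'_j]$ with $N'_jQ'/q'_j\equiv d-T\pmod{q'_j}$. Then
$$\sum_jN'_jQ'/q'_j\le3d^{1-\varepsilon}\log_2d\le d-T .$$
Adding at most $c'$ copies of $Q'$ gives a block $(b_j)$ of level $Q'$ with sum $d-T$.

Let $X$ be the resulting hypersurface of type II. For large $d$ it satisfies
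$$\iota=1,\qquad n+1\le2d^{2\varepsilon},\qquad a\ge d^{1-7\varepsilon},\qquad h\le d^{7\varepsilon}.$$
Since $21\varepsilon<1$, we have $4hd\le a^2$. By Proposition 4.1, $X$ is birationally superrigid and $\operatorname{Cl}(X)=\mathbb Z\cdot K_X$.

The divisor $D=\{u=0\}$ is anticanonical. Take a point of $\widehat X$ with $u=x=0$ and $g(y)\ne0$. Near it, the $x_i$ and $y_j$ are local coordinates on $\widehat X$, and $u$ is a unit times $f(x)$. Hence
$$\alpha(X)\le\operatorname{lct}(X,D)\le\operatorname{lct}_0(f)\le\sum_i\frac{a_i}d=\frac Td .$$
Therefore
$$\delta(X)\le(n+1)\frac Td\le6\,d^{-3\varepsilon}\log_2d,$$
which tends to $0$ as $d\to\infty$. ∎
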